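# Big R = T for Bianchi manifolds, and the size of mod p Hecke eigenspaces for GLₙ over CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a big $R=\mathbb T$ theorem for $\mathrm{GL}_2$ over an imaginary quadratic field in which $p$ splits, under Taylor–Wiles hypotheses and local unobstructedness. The main step holds for $\mathrm{GL}_n$ over CM fields: generic non-Eisenstein mod $p$ Hecke eigenspaces in completed cohomology have Gelfand–Kirillov dimension at most that of the flag variety.

## 1. Introduction

Let $E/\mathbb Q_p$ be a sufficiently large finite extension, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. Valuations satisfy $\operatorname{val}(p)=1$, and $\|\cdot\|=p^{-\operatorname{val}}$.

Let $F$ be a CM field containing an imaginary quadratic field, and assume that every $p$-adic place of $F^+$ splits in $F$. Let $S$ be the set of places above a finite set of primes containing $p$ and the primes ramified in $F$. Fix $n\ge2$ and a tame level $U^p=\prod U_v$, with $U_v\subset \mathrm{GL}_n(\mathcal O_{F_v})$ and equality outside $S$. The completed homology of the locally symmetric spaces for $\mathrm{GL}_n/F$ is
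$$\widetilde H_i=\varprojlim_{U_p}H_i(X_{U^pU_p},\mathcal O).$$

Let $\mathfrak m$ be a maximal ideal of the spherical Hecke algebra in its support, with residue field $k$. Let $\bar\rho:G_{F,S}\to \mathrm{GL}_n(k)$ be the associated representation [Sch]. **We assume that $\bar\rho$ is absolutely irreducible and decomposed generic.** The latter means that there is a prime $l$ not below $S$, totally split in $F$, such that for each $v\mid l$ the eigenvalues of $\bar\rho(\mathrm{Frob}_v)$ satisfy $\alpha_i/\alpha_j\ne l$ for $i\ne j$.

**Theorem A.** *Let $n=2$, let $F$ be imaginary quadratic, and let $p>2$. Suppose that $\bar\rho(G_{F(\zeta_p)})$ is enormous [ACC, §6.2] and that $H^0(F_v,\operatorname{ad}\bar\rho(1))=0$ for all $v\in S$. Let $R$ be the universal deformation ring of $\bar\rho$, with no local conditions. Let $\mathbb T$ be the closure of the Hecke algebra in the endomorphisms of $M=\widetilde H_{1,\mathfrak m}$. Then:*

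1. *$R\cong\mathbb T$, and this ring is a complete intersection of the expected dimension $6$.*
2. *$M$ is faithfully flat over $R$, and $M/\mathfrak mM$ has Gelfand–Kirillov dimension $2$.*
3. *Every continuous lift $G_{F,S}\to\mathrm{GL}_2(\overline{\mathbb Z}_p)$ of $\bar\rho$ has a nonzero Hecke eigenspace in completed $H^1$.*

The conditions on the image hold if $p\geq7$ and the image contains $\mathrm{SL}_2(\mathbb F_p)$ ([GN, §3.2], [AN, Lemma 2.3]). We do not prove that $R$ is $\mathcal O$-flat. By (2), this is equivalent to $M$ having no $p$-torsion.

**Theorem B.** *For all $n$, $F$, $p$ as above and every $i$, the Gelfand–Kirillov dimension of $\widetilde H_i/\mathfrak m\widetilde H_i$ is at most $[F:\mathbb Q]\,n(n-1)/2$.*

Along the way we answer the question of [DPS1, Remark 6.2] for general linear groups.

**Theorem C.** *For any finite extension $K/\mathbb Q_p$, an admissible Banach representation of $\mathrm{GL}_n(K)$ with an infinitesimal character has Gelfand–Kirillov dimension at most $[K:\mathbb Q_p]\,n(n-1)/2$.*

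### Previous results

The big $R=\mathbb T$ theorems of Gouvêa–Mazur, Böckle, Chenevier and Allen use density of classical points. This is not expected to hold in positive defect, for example for Bianchi manifolds.

Following Calegari and Emerton, Gee and Newton [GN] gave a conditional proof in positive defect. One of their hypotheses is the $\mathrm{PGL}_n$ form of Theorem B. For Bianchi manifolds with $p$ split, they deduced it from a conjectural local–global compatibility. Ivančić [Iv] has since proved local–global compatibility results for $\mathrm{GL}_2$ when $[F:\mathbb Q]>2$.

In defect zero, the mod $p$ bound is known in many cases for forms of $\mathrm{GL}_2$; see [BHHMS] and [DL]. Sorgdrager [So1] proved Theorem C for $n=2$ and $p>2$. I understand that his thesis [So2], which I have not consulted, extends this case to families.

In the setting of Theorem B, Ivančić and McDonald [IM] obtained the bound $[F:\mathbb Q]n(n-1)-1$ for eigenspaces in characteristic zero. For $n=2$ and $p>2$, [So1] improves this to $[F:\mathbb Q]$. Because of possible $p$-torsion, these results do not bound the mod $p$ eigenspace, which is what $R=\mathbb T$ requires.

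### Method

The key idea is Sorgdrager's [So1], which builds on [ST]. At radii close to $1$, the symbol of a relation coming from the centre of the enveloping algebra constrains the graded module of the reduction mod $p$, and an Iwahori-type valuation makes this constraint sharp.

We combine it with a dimension estimate for polynomial nilpotent matrices (§3) and a growth estimate for Sen weights (§4). We pass from $\mathrm U(n,n)$ to $\mathrm{GL}_n$ by duality, as in [IM]. Finally we patch and use miracle flatness, as in [GN]. A multiplicity argument removes the nilpotent ideals that occur at Taylor–Wiles level.

## 2. Dimension theory

Let $H$ be a uniform pro-$p$ group and $\Lambda=\mathcal O[[H]]$. This includes the rings $\mathcal O[[H]][[t_1,\dots,t_s]]$. The ring $\Lambda$ is a Noetherian Auslander regular local domain [Ve]. For a finitely generated module $L$, put
$$j(L)=\min\{i:\operatorname{Ext}^i_\Lambda(L,\Lambda)\neq0\},\qquad \dim L=\dim H+1-j(L).$$
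If $\varpi L=0$, this is the Gelfand–Kirillov dimension. We call $L$ Cohen–Macaulay (CM) if exactly one of these Ext groups is nonzero. We use the following standard facts ([Le], [Ve], [GN, Appendix A], [So1, §6.1]).

- The dimension of an extension is the maximum of the two dimensions, and $\dim\operatorname{Ext}^i(L,\Lambda)\le\dim L$.
- Dimension is unchanged by shrinking $H$ or by inflation.
- Nonzero submodules of a CM module have full dimension.
- Modules of dimension $\le c$ have finite length $\ell_c$ modulo those of dimension $<c$.
- Given a complete filtration on $k[[H]]$ with polynomial graded ring, the dimension of a $k[[H]]$-module is the Krull dimension of its graded module for any good filtration.

**Lemma 2.1.** *Let $\mathcal C_c$ be the class of $\Lambda[[t_1,\dots,t_s]]$-modules $L$, finitely generated over $\Lambda$, with $\dim L/(t)L\le c$. It is closed under subquotients, extensions and the functors $\operatorname{Ext}^i_\Lambda(-,\Lambda)$.*

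*Proof.* Quotients and extensions are clear. For $L'\subset L$, the Artin–Rees lemma for centrally generated ideals makes $L'/(t)L'$ a subquotient of some $L/(t)^aL$.

For Ext, induct on the number of $t_j$ not killing $L$. If there are none, then $\dim L\le c$ and we are done. Otherwise choose one. By induction, the Ext groups of $L[t_j]$ and $L/t_jL$ lie in $\mathcal C_c$, hence so do those of the cone of $t_j:L\to L$. Thus $\operatorname{Ext}^i(L,\Lambda)/t_j\in\mathcal C_c$, which suffices. ∎

**Lemma 2.2.** *Let $L$ be CM, and let $f_1,\dots,f_r$ be commuting topologically nilpotent endomorphisms with $\dim L/(f)L\le\dim L-r$. Then $f_1,\dots,f_r$ is $L$-regular, and $L/(f)L$ is CM of dimension $\dim L-r$.*

*Proof.* First, for any $L\neq0$ and a single $f$, we have $\dim L/fL\ge\dim L-1$. Indeed, for large $a$, the map $f$ is injective on $L_0=L/L[f^a]\cong f^aL$. If $\dim L_0<\dim L$, then $\dim L/fL=\dim L$. Otherwise, with $j=j(L)$, the module $\operatorname{Ext}^j(L_0,\Lambda)/f$ is nonzero by Nakayama's lemma and embeds in $\operatorname{Ext}^{j+1}(L_0/f,\Lambda)$.

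So in the lemma each $f_i$ lowers the dimension by exactly one. With $c=\dim L$, we get $\ell_c(L[f_1])=\ell_c(L/f_1L)=0$, hence $L[f_1]=0$. The long exact Ext sequence shows that $L/f_1L$ is CM. Now iterate. ∎

## 3. Polynomial nilpotent matrices

The next lemma is in the spirit of Laumon's theorem on the global nilpotent cone [La].

**Lemma 3.1.** *Let $e\ge1$. Over any algebraically closed field, the variety of nilpotent $n\times n$ polynomial matrices*
$$\xi(u)=A_0+A_1u+\dots+A_eu^e,$$
*with $A_0$ upper triangular and $A_e$ lower triangular, has dimension at most $e\,n(n-1)/2$.*

*Proof.* View $\xi$ as a section of $\mathfrak{gl}_n\otimes\mathscr O(e)$ on $\mathbb P^1$. The subbundles $\ker\xi^i$ define a map from $\mathbb P^1$ to a partial flag variety $\mathcal P$, of dimension $r\le n(n-1)/2$. Let $\mathfrak p\supset\mathfrak n$ be the resulting bundles of parabolic subalgebras and nilradicals. Then $\xi$ is a section of $\mathfrak n(e)$. So it lifts to a section $s$ of the smooth fibration $Y\to\mathbb P^1$ obtained by twisting the cotangent fibres of $T^*\mathcal P$ by $\mathscr O(e)$.

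The bundle $\mathcal T=s^*T_{Y/\mathbb P^1}$ is an extension of $\mathfrak{gl}_n/\mathfrak p$ by $\mathfrak n(e)$. Since $\mathfrak n\cong(\mathfrak{gl}_n/\mathfrak p)^\vee$, it has rank $2r$ and degree $re$.

The group action gives a map $\mathfrak{gl}_n\otimes\mathscr O\to\mathcal T$, which is generically surjective. Indeed, at the generic point the centralizer of $\xi$ lies in $\mathfrak p$ and has dimension $\sum_i(\dim\ker\xi^i/\ker\xi^{i-1})^2=\dim\mathfrak p/\mathfrak n$. Hence $[\mathfrak p,\xi]=\mathfrak n$.

Let $B^\pm$ be the upper and lower triangular groups. Being nilpotent, $A_0$ and $A_e$ are strictly triangular. Therefore $s(0)$ lies in the conormal bundle $Z_0$ of a $B^+$-orbit on $\mathcal P$, and $s(\infty)$ lies in the conormal bundle $Z_\infty$ of a $B^-$-orbit. Both are smooth of dimension $r$.

Consider the scheme of sections meeting $Z_0$ at $0$ and $Z_\infty$ at $\infty$. Its tangent space at $s$ is $H^0(\mathcal T')$, for a subsheaf $\mathcal T'\subset\mathcal T$ of colength $2r$. As $Z_0$ is $B^+$-stable and $Z_\infty$ is $B^-$-stable, the sheaf
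$$\{\eta\in\mathfrak{gl}_n\otimes\mathscr O:\eta(0)\in\mathfrak b^+,\ \eta(\infty)\in\mathfrak b^-\}\cong\mathscr O^n\oplus\mathscr O(-1)^{n^2-n}$$
maps to $\mathcal T'$, with torsion cokernel. So $H^1(\mathcal T')=0$, and Riemann–Roch gives $h^0(\mathcal T')=re$.

There are finitely many choices of $\mathcal P,Z_0,Z_\infty$. The degrees of the $\ker\xi^i$ are bounded, since $\operatorname{im}\xi^i\subset\mathscr O(ie)^n$. Our variety is thus covered by the images of finitely many varieties of dimension at most $e\,n(n-1)/2$. ∎

## 4. Growth of Sen weights

We run the Tate–Sen method ([Ta], [BC]) while keeping track of constants. For an operator $\phi$, the inequality $\operatorname{val}(\phi)\ge a$ means that $\phi$ raises valuations by at least $a$.

Let $K/\mathbb Q_p$ be finite, $K_N=K(\mu_{p^N})$, and $\chi$ the cyclotomic character. In Lemmas 4.1 and 4.2, assume that $K_\infty/K$ is totally ramified, with Galois group topologically generated by $\gamma$, where $\chi(\gamma)=1+p^h$ and $h\ge2$. This holds after a finite extension. As $\gamma$ lies in wild inertia,
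$$\operatorname{val}\big((\gamma-1)|_{K_N}\big)\ge 1/e(K_N/\mathbb Q_p)\ge p^{-N}/[K:\mathbb Q_p].\tag{1}$$

**Lemma 4.1.** *There is a constant $C_0$ such that, for all large $N$, there is a $\gamma$-stable decomposition $\widehat K_\infty=K_N\oplus X_N$ for which both projections and $(\gamma-1)^{-1}|_{X_N}$ have valuation $\ge-C_0p^{-N}$.*

*Proof.* Put $\Phi_j=\mathbb Q_p(\mu_{p^j})$. The different $\mathfrak d_j$ of $K_j/\Phi_j$ has valuation $O(p^{-j})$ [Ta, §3.2]. Using trace-dual bases, we get
$$\mathcal O_{K_\infty}\subset\mathfrak d_j^{-1}\mathcal O_{K_j}[\mu_{p^\infty}].$$
Hence the normalized trace $R_j:K_\infty\to K_j$ has valuation $\ge-O(p^{-j})$. Also, the tensor product valuation on $K_j\otimes_{\Phi_j}\Phi_\infty=K_\infty$ differs from $\operatorname{val}$ by $O(p^{-j})$.

The field $K_\infty$ is the direct sum of $K_N$ and the spaces $K_{j-1}\zeta$, where $j>N$ and $\zeta=\zeta_{p^j}^a$ with $0<a<p$. The projection to $K_{j-1}\zeta$ is $x\mapsto\zeta R_{j-1}(\zeta^{-1}x)$. It therefore suffices to invert $\gamma-1$ on $K_{j-1}\zeta$ with loss $O(p^{-j})$.

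With $\zeta'=\zeta^{p^h}$, we have
$$(\gamma-1)(z\zeta)=\zeta\big((\zeta'-1)\gamma z+(\gamma-1)z\big).$$
Give $K_{j-1}=K_{j-c}\otimes_{\Phi_{j-c}}\Phi_{j-1}$ the tensor product valuation, for a fixed large $c$. Put $\pi=\zeta^p-1$. The operator $(\zeta'-1)\gamma$ raises this valuation by exactly $p^{h-1}\operatorname{val}(\pi)=O(p^{-j})$.

The operator $\gamma-1$ raises it by strictly more. On $\Phi_{j-1}$ it has valuation at least $\operatorname{val}(\gamma\pi/\pi-1)=(p^h-1)\operatorname{val}(\pi)$, and on $K_{j-c}$ we use (1) and the choice of $c$. A geometric series now gives the required inverse. ∎

**Lemma 4.2.** *There is a constant $C_1$, depending only on $K$, with the following property. Let $B$ be a $\mathbb Q_p$-Banach algebra, and let $\rho:G_K\to B^\times$ be a continuous homomorphism with $\operatorname{val}(\rho(g)-1)\ge\theta$ for all $g$, where $0<\theta\le1$. Then, for some $N$, there is $\Theta\in B\otimes K_N$ with $\|\Theta\|\le C_1/\theta$ whose image in each continuous finite-dimensional representation of $B$ is a matrix of the Sen operator.*

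*Proof.* We first descend the cocycle $\rho$ from $B\widehat\otimes\mathbb C_p$ to $B\widehat\otimes\widehat K_\infty$. Let $U$ be a cocycle on $\mathcal H=G_{K_\infty}$ with $\operatorname{val}(U-1)\ge a\ge\theta$. Choose an open normal subgroup $\mathcal H'$ on which $\operatorname{val}(U-1)\ge a+2$. By [Ta, §3.2] there is $\alpha\in\mathbb C_p^{\mathcal H'}$ of trace $1$ with $\operatorname{val}(\alpha)\geq-\theta/2$.

The element $Y=\sum_{g\in\mathcal H/\mathcal H'}U_g\,g(\alpha)$ satisfies $\operatorname{val}(Y-1)\ge a-\theta/2$, and $\operatorname{val}(Y^{-1}U_g\,g(Y)-1)\ge a+1$ on $\mathcal H$. Iterating, we replace $\rho$ by a cocycle trivial on $\mathcal H$. Its value $U\in B\widehat\otimes\widehat K_\infty$ at $\gamma$ has $\operatorname{val}(U-1)\ge s:=\theta/2$.

Next choose $N$ as in Lemma 4.1 with $c:=C_0p^{-N}\le s/5$ and $p^N=O(1/\theta)$. Write $U=1+U_1+U_2$ according to that lemma, with $\operatorname{val}(U_1)\ge s-c$ and $\operatorname{val}(U_2)\ge b\ge s-c$. For $V=(1-\gamma)^{-1}U_2$,
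$$(1+V)^{-1}U\,\gamma(1+V)=1+U_1+(\text{terms of valuation}\ge b+s-3c).$$
After projecting again, the bound on $U_1$ is preserved and $b$ increases by at least $c$. In the limit we obtain a cohomologous $U'\in B\otimes K_N$ with $\operatorname{val}(U'-1)\ge4c$.

By (1), the operator $\tilde\gamma:y\mapsto U'\gamma(y)$ on $B\otimes K_N$ has $\operatorname{val}(\tilde\gamma-1)\ge c'p^{-N}$, where $c'>0$ depends only on $K$. Its $p^N$-th power is multiplication by an element $W$, and $\operatorname{val}(W-1)\ge\min(1,c')$ by the binomial theorem. Then $\Theta=\log W/\log\chi(\gamma^{p^N})$ has norm $O(p^N)=O(1/\theta)$. It specializes to the Sen operator by the definition of that operator. ∎

For rational $\theta>0$, let $\mathcal A_\theta$ be the affinoid $E$-algebra of the polydisc $\operatorname{val}(t_i)\ge\theta$, $1\le i\le s$, with its Gauss norm.

**Proposition 4.3.** *Let $K/\mathbb Q_p$ be any finite extension, $T$ a quotient of $\mathcal O[[t_1,\dots,t_s]]$, and $D$ a continuous $n$-dimensional determinant of $G_K$ over $T$, in the sense of [Ch]. There is a constant $C$ such that, for all $\tau:K\to E$, all $1\le j\le n$ and all small $\theta$, there is $f\in\mathcal A_\theta$ with the following properties.*

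- *$\|f\|\le(C/\theta)^j$.*
- *At each point $x:T\to\overline{\mathbb Z}_p$ of the polydisc, $f(x)$ is the sum of the $j$-th powers of the $\tau$-Sen weights of $D_x$.*

*Proof.* Choose a finite extension $K'$ to which Lemma 4.2 applies and on which $D$ is residually trivial. The Cayley–Hamilton quotient $A$ of $T[[G_{K'}]]$ is finite over $T$, and $G_{K'}\to A^\times$ is continuous [WE, Proposition 3.6]. The image of $G_{K'}$ in $A/\mathfrak m_TA$ is a finite group of unipotent elements, hence a $p$-group. So the ideal $I$ generated by $\mathfrak m_T$ and all $g-1$ satisfies $I^a\subset\mathfrak m_TA$ for some $a$.

Let $\theta\le\operatorname{val}(\varpi)$ and $B=A\otimes_{\mathcal O[[t]]}\mathcal A_\theta$. Define $\operatorname{val}(y)$ as the supremum of
$$\min_i\big(r_i\theta/a+\operatorname{val}(f_i)\big)\quad\text{over all expressions } y=\sum a_if_i,\ a_i\in I^{r_i},\ f_i\in\mathcal A_\theta.$$
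This differs by at most $\theta$ from the quotient valuation obtained by taking all $r_i=0$. Thus $B$ is a Banach algebra, $\operatorname{val}(g-1)\ge\theta/a$, and the trace $B\to T\otimes\mathcal A_\theta$ has norm at most $p$.

Lemma 4.2 gives $\operatorname{tr}(\Theta^j)\in(T\otimes\mathcal A_\theta)\otimes_{\mathbb Q_p}K'_N$, of norm $O(\theta^{-j})$. Its values lie in $\overline{\mathbb Q}_p\otimes K$, because the Sen polynomial is defined over $K$. Apply a $K$-linear projection $K'_N\to K$ of norm one, apply $\tau$, and lift to $\mathcal A_\theta$. ∎

## 5. The local bound

In this section $G=\prod_v\mathrm{GL}_n(K_v)$ is a finite product, $\mathfrak g$ is its Lie algebra over $\mathbb Q_p$, and
$$\delta=\sum_v[K_v:\mathbb Q_p]\,n(n-1)/2.$$
For $\tau:K_v\to E$ and $1\le j\le n$, let $z_{\tau,j}$ be the central element of $U(\mathfrak g_E)$ that acts on the algebraic representation $V_\lambda$ by $\sum_a(\lambda_{\tau,a}+n-a)^j$. It has degree $j$. The leading terms of these elements generate the invariants of $\operatorname{Sym}\mathfrak g_E$.

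### 5.1. Weights

Let $K_v$ have ramification index $e$, uniformizer $\pi$ and residue field $k_v$. Give $M_n(K_v)$ the valuation
$$\nu\Big(\sum c_{ab}E_{ab}\Big)=\min_{a,b}\Big(\operatorname{val}(c_{ab})+\frac{b-a}{en}\Big).$$
Its graded ring is $M_n(k_v[u^{\pm1}])$, where $u$ is the symbol of $\pi$. The elements $\beta\pi^jE_{ab}$ with $0\le\nu<1$, where $\beta$ runs through lifts of an $\mathbb F_p$-basis of $k_v$, form an orthogonal $\mathbb Q_p$-basis. Let $(\xi_i)$ be the union of these bases over $v$.

Let $(x_i)$ be the basis of $\mathfrak g$ dual to $(\xi_i)$ under $p^{-c}$ times the trace form, with $c$ large. Choose a rational $w$ slightly below $p/(p-1)$, so that
$$w_i:=w-\nu(\xi_i)\in\Big(\frac1{p-1},\frac p{p-1}\Big).$$
Give $x_i$ valuation $w_i$ in $\operatorname{Sym}\mathfrak g_E$. A polynomial $P$ then has an initial form $\operatorname{in}(P)\in k[\varepsilon^{\pm1}][X]$, where $\varepsilon$ is the symbol of $\varpi$ and $X_i$ is that of $x_i$.

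Put $\Xi=\sum x_i\otimes\xi_i$, and write $\Xi^n=\sum P_i\otimes\xi_i$. The $P_i$ are homogeneous of degree $n$. By Cayley–Hamilton they lie in the ideal generated by the invariants of positive degree.

**Lemma 5.1.** *The set $Z$ of points of $\bar k^{\dim\mathfrak g}$ at which every $\operatorname{in}(P_i)$ vanishes identically in $\varepsilon$ has dimension at most $\delta$.*

*Proof.* Every term of $\Xi$ has valuation $w$, so its symbol is $\sum X_i\bar\xi_i$. The coordinates of the $n$-th power of this symbol are each either zero or $\operatorname{in}(P_i)$. Hence $\sum X_i\bar\xi_i$ is nilpotent on $Z$. For each $v$ and each embedding $k_v\to\bar k$, it gives a matrix of the shape in Lemma 3.1, and together these matrices determine $X$. ∎

### 5.2. Distribution algebras

Let $h_i=\exp(x_i)$, $H=\exp(\bigoplus\mathbb Z_px_i)$, $\Lambda=\mathcal O[[H]]$ and $b_i=h_i-1\in\Lambda$. For $c$ large, the Campbell–Hausdorff formula shows that $H$ is uniform, that $[H,H]\subset H^{p^2}$, and that $\prod h_i^{a_i}\mapsto\min(\operatorname{val}(a_i)+w_i)$ is a $p$-valuation.

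Let $\mathcal D_{N,\theta}$ be the completion of $\Lambda[[t]][1/p]$ for
$$\operatorname{val}\Big(\sum c_{\alpha\beta}b^\alpha t^\beta\Big)=\min\Big(\operatorname{val}(c_{\alpha\beta})+p^{-N}\sum_i w_i\alpha_i+\theta|\beta|\Big).$$
Write $\mathcal D_N$ for the version without $t$. The norm is submultiplicative [ST, §4]. For large $N$, the inclusion $[H,H]\subset H^{p^2}$ gives $\operatorname{val}(b_ib_j-b_jb_i)>(w_i+w_j)/p^N$. Writing $X_i$ for the symbol of $b_i$, we get
$$\operatorname{gr}\Lambda[[t]]=k[\varepsilon][X,t],\qquad\operatorname{gr}\mathcal D_{N,\theta}=k[\varepsilon^{\pm1}][X,t].$$
In particular these Banach algebras are Noetherian domains, and $\mathcal D_N$ is flat over $\Lambda$ [ST, Propositions 1.1 and 1.2].

The algebra $U(\mathfrak g_E)$ maps to $\mathcal D_N$ by $x_i\mapsto\log(1+b_i)$, and the $z_{\tau,j}$ map to central elements. The bounds on $w_i$ imply that the term of degree $p^N$ in the logarithm strictly dominates. So
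$$p^Nx_i\ \text{ has valuation } w_i\text{ and symbol } X_i^{p^N}.\tag{2}$$

Fix a rational $\mu>0$. Filter $k[[H]][[t]]$ by $\deg b_i=w_i$ and $\deg t_j=\mu$; its graded ring is $k[X,t]$. The following lemma sharpens [So1, Proposition 5.1], with essentially the same proof.

**Lemma 5.2.** *Let $M=\Lambda[[t]]^a/J$ have no $\varpi$-torsion, and give $\bar M=M/\varpi M$ the quotient filtration. Let $N$ be large and $\theta=\mu/p^N$. If $y\in\mathcal D_{N,\theta}$ kills $\mathcal D_{N,\theta}\otimes_{\Lambda[[t]]} M$, then its symbol kills $(\operatorname{gr}\bar M)[\varepsilon^{\pm1}]$.*

*Proof.* Let $\bar J$ be the image of $J$ modulo $\varpi$. Choose finitely many $v_i\in J$ whose reductions have symbols generating $\operatorname{gr}\bar J$. Once $\deg(\bar v_i)/p^N<\operatorname{val}(\varpi)$, the symbol of $v_i$ equals that of $\bar v_i$.

Let $u\in J$ have valuation $r$. By completeness, $\bar u=\sum\bar c_i\bar v_i$ with every term of degree at least $p^Nr$. Lifting the $\bar c_i$ coefficientwise gives
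$$u=\sum c_iv_i+\varpi u_1,$$
with all terms of valuation at least $r$. As $M$ has no $\varpi$-torsion, $u_1\in J$. Repeat with $u_1$, and continue until the remainder $\varpi^ju_j$ has valuation greater than $r$. This shows that the symbol of $u$ lies in $(\operatorname{gr}\bar J)[\varepsilon]$.

Since $J[1/p]$ is dense in $\mathcal D_{N,\theta}J$, all symbols of the latter lie in $(\operatorname{gr}\bar J)[\varepsilon^{\pm1}]$. Apply this to $y$ times each basis vector. ∎

**Proposition 5.3.** *Let $M$ be a finitely generated $\Lambda[[t]]$-module without $\varpi$-torsion. Suppose there is a constant $C$ such that, for all large $N$, all small $\theta$ and all $\tau,j$, some $f_{\tau,j}\in\mathcal A_\theta$ of norm at most $(C/\theta)^j$ makes $z_{\tau,j}-f_{\tau,j}$ nilpotent on $\mathcal D_{N,\theta}\otimes_{\Lambda[[t]]} M$. Then $\dim M/(\varpi,t)M\le\delta$.*

*Proof.* Let $P$ be one of the nonzero $P_i$. Choose $A_{\tau,j}\in U(\mathfrak g_E)$ of degree at most $n-j$ such that $\sum A_{\tau,j}z_{\tau,j}$ has leading term $P$. With $\theta=\mu/p^N$, put
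$$y=p^{Nn}\sum_{\tau,j}A_{\tau,j}(z_{\tau,j}-f_{\tau,j}).$$
The elements $z_{\tau,j}-f_{\tau,j}$ are central, so $y$ acts nilpotently on $\mathcal D_{N,\theta}\otimes M$.

By (2), the norms of $p^{N(n-j)}A_{\tau,j}$ are bounded independently of $N$. Also $\|p^{Nj}f_{\tau,j}\|\le(C/\mu)^j$. We can therefore fix $\mu$ so large that, for each $P$ and all large $N$, the terms involving $f_{\tau,j}$ have valuation greater than $\operatorname{val}(P)$.

The rest of $y$ is $P(p^Nx)+O(p^N)$, with monomials written in a fixed order. By (2), for large $N$ the symbol of $y$ is $\operatorname{in}(P)(X^{p^N})$. Apply Lemma 5.2 to a power of $y$. It shows that every point $(X,t)$ in the support of $\operatorname{gr}\bar M$ satisfies $X^{p^N}\in Z$.

The graded module of $\bar M/(t)\bar M$ is a quotient of $(\operatorname{gr}\bar M)/(t)$. Lemma 5.1 now gives the bound. ∎

**Proof of Theorem C.** Apply Proposition 5.3 to a $\Lambda$-lattice in the dual of the representation, with no variables $t$ and with $f_{\tau,j}$ the values of the infinitesimal character. The dimension of the representation equals that of the reduction of this lattice [DPS1, Proposition 3.5]. ∎

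### 5.3. Interpolation from classical points

We obtain the relations in Proposition 5.3 by a density argument, following the idea of [DPS2].

**Lemma 5.4.** *For large $N$, the algebra $\mathcal D_N$ acts continuously on each $V_\lambda$. If $y\in\mathcal D_N$ kills $V_\lambda$ for all dominant $\lambda$ outside a proper Zariski closed set, then $y=0$.*

*Proof.* Use the coordinates $a\mapsto\prod h_i^{a_i}$ on $H$. The Mahler coefficients of $\phi\in E\langle a\rangle$ satisfy $|\phi_\alpha|\le|\alpha!|\,\|\phi\|$. Since $w_i/p^N<1/(p-1)$, each $y=\sum c_\alpha b^\alpha$ defines a continuous functional $\phi\mapsto\sum c_\alpha\phi_\alpha$ on $E\langle a\rangle$, and this functional determines $y$. Applying it to matrix coefficients gives the actions.

As matrices, $\prod h_i^{a_i}=1+\sum u_i(a)x_i$ with $u_i\in a_i+p\mathbb Z_p\langle a\rangle$, since $c$ is large. So polynomials in the matrix entries are dense in $E\langle a\rangle$, and an element killing every $V_\lambda$ is zero.

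Finally, choose a nonzero central $z\in U(\mathfrak g_E)$ killing the excluded $V_\lambda$. Then $zy=0$, and $\mathcal D_N$ is a domain. ∎

**Theorem 5.5.** *Let $M$ be a finitely generated torsion-free $\Lambda$-module, with a commuting continuous action of a complete Noetherian local $\mathcal O$-algebra $T$ with residue field $k$. Let $D_v$ be continuous $n$-dimensional determinants of the groups $G_{K_v}$ over $T$. Suppose that, for all dominant $\lambda$ outside a proper Zariski closed set:*

- *$T[1/p]$ acts semisimply on $\operatorname{Hom}_\Lambda(M,V_\lambda)$;*
- *at each eigensystem, the $\tau$-Sen weights are $\pm(\lambda_{\tau,a}+n-a)+\kappa$, $1\le a\le n$, for a fixed sign and a fixed integer $\kappa$.*

*Then $\dim M/\mathfrak m_TM\le\delta$.*

*Proof.* Write $T$ as a quotient of $\mathcal O[[t]]$, and fix $z=z_{\tau,j}$. Take the linear combination of power sums from Proposition 4.3 that undoes the sign and the shift. This gives functions $f_\theta\in\mathcal A_\theta$ of norm $O(\theta^{-j})$. They agree with each other at the points of $T$ where they are defined. At each of the given eigensystems in its polydisc, $f_\theta$ equals the scalar by which $z$ acts on $V_\lambda$.

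Fix $N$ and $\theta$, and put $M_N=\mathcal D_N\otimes_\Lambda M$. A power of each $t_i$ maps $M$ into $\mathfrak m_\Lambda M$, so it has norm less than $1$ on $M_N$. For small enough $\eta\le\theta$, the algebra $\mathcal A_\eta$ therefore acts continuously on $M_N$. Its polydisc contains all eigensystems on
$$\operatorname{Hom}_\Lambda(M,V_\lambda)=\operatorname{Hom}_{\mathcal D_N}(M_N,V_\lambda).$$
By semisimplicity, $z-f_\eta$ kills this space for the given $\lambda$.

As $M$ is torsion-free, it embeds in some $\Lambda^a$. By flatness, $M_N\subset\mathcal D_N^a$. Each coordinate of an element of $(z-f_\eta)M_N$ kills all the given $V_\lambda$. So $(z-f_\eta)M_N=0$ by Lemma 5.4.

The natural map $M_N\to\mathcal D_{N,\theta}\otimes_{\Lambda[[t]]}M$ is continuous and commutes with the $t_i$, and its image generates the target. Hence $z-f_\eta$ kills the target. By the affinoid Nullstellensatz, $f_\eta-f_\theta$ is nilpotent in $T\otimes\mathcal A_\theta$. Thus $z-f_\theta$ acts nilpotently on the target, and Proposition 5.3 applies. ∎

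## 6. Proof of Theorem B

Let $\widetilde G=\mathrm U(n,n)$ be the quasi-split unitary group for $F/F^+$, and let $P$ be its Siegel parabolic. Its locally symmetric spaces $\widetilde X$ have real dimension $2d$, where $d=n^2[F^+:\mathbb Q]$. Write $\partial$ for their Borel–Serre boundary. At $p$, the group is $\prod_{v\mid p}\mathrm{GL}_{2n}(F_v^+)$. Take $H$ and $\Lambda$ as in §5 for this group.

Let $\widetilde{\mathfrak m}$ be the pullback of $\mathfrak m$ under the unnormalized Satake map. Its Galois representation is $\bar\rho\oplus\bar\rho^{c,\vee}(1-2n)$.

We may assume that this sum is decomposed generic. To see this, take a large prime $r$ and a prime factor $q$ of $(l^r-1)/(l-1)$, so that $l$ has order $r$ modulo $q$. Choose a Dirichlet character $\psi$ modulo $q$, of $r$-power order, with $\psi(l)$ of order $r$. After twisting $\bar\rho$ by $\psi$, genericity of the sum at $l$ excludes only finitely many values of $\psi(l)^2$, so it holds for large $r$. The twist requires enlarging $E$ and $S$ and shrinking $U^p$ by an index prime to $p$. The bound for the new data implies the bound for the old.

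We use three known results. Let $\mathfrak n$ be a maximal ideal for $\widetilde G$ whose Galois representation is decomposed generic and is a sum of two absolutely irreducible representations of dimension $n$.

**(U1)** $H^i(\widetilde X,k)_{\mathfrak n}=0$ for $i<d$, and $H_c^i(\widetilde X,k)_{\mathfrak n}=0$ for $i>d$. This is [CS, Theorem 1.1]; [Ko, Theorem 1.3] includes the case $F^+=\mathbb Q$.

**(U2)** Only the Siegel stratum contributes to the cohomology of $\partial$ localized at $\mathfrak n$ [ACC, Theorem 2.4.2 and its proof]. In each degree, the completed cohomology of that stratum is a finite sum of representations induced from $P$ at $p$. The inducing representations are completed cohomology groups of $\mathrm{GL}_n/F$ in the same degree. For a suitable tame level of $\widetilde G$, one summand has tame level $U^p$, with Hecke action through the Satake map. See [ACC, §5.4], [CE2, §1.5] and [IM, §2].

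**(U3)** Suppose that no Kostant translate $w\cdot\lambda$, $w\in W^P$, is the weight of a cuspidal representation of $\mathrm{GL}_n/F$. Then $H^d(\widetilde X,V_\lambda)_{\mathfrak n}$ is a semisimple Hecke module with cuspidal eigensystems. These have Galois representations with Hodge–Tate weights $\lambda_{\tau,a}+2n-a$ [ACC, Theorems 2.4.11 and 2.3.3].

By Clozel's purity lemma and $n\ge2$, the weights excluded in (U3) lie in finitely many affine hyperplanes.

These results apply to $\widetilde{\mathfrak m}$ and to $\iota\widetilde{\mathfrak m}$, where $\iota$ inverts double cosets, since $\iota$ replaces the Galois representation by a twist of its dual.

The manifolds $X_U$ are noncompact of dimension $d-1$. So (U2) gives $\widetilde H_i(\partial)_{\mathfrak n}=0$ for $i\ge d-1$. Consider the exact sequence
$$\widetilde H_i(\partial)\to\widetilde H_i(\widetilde X)\to\widetilde H_i^{BM}(\widetilde X)\to\widetilde H_{i-1}(\partial)\to\widetilde H_{i-1}(\widetilde X).\tag{3}$$
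Together with (U1), it shows that $\widetilde H_*(\widetilde X)_{\mathfrak n}$ is concentrated in degree $d$, where it equals $\widetilde H^{BM}_d(\widetilde X)_{\mathfrak n}$. Poincaré duality [CE2, §1.3] then gives
$$\widetilde H^{BM}_{d-j}(\widetilde X)_{\mathfrak n}\cong\operatorname{Ext}^j_\Lambda\big(\widetilde H_d(\widetilde X)_{\iota\mathfrak n},\Lambda\big),\tag{4}$$
with the Hecke actions matched by $\iota$.

Put $L=\widetilde H_d(\widetilde X)_{\iota\widetilde{\mathfrak m}}$. By (4) with $j=0$, it is a dual module, hence torsion-free over $\Lambda$, as observed in [IM]. The spaces $\operatorname{Hom}_\Lambda(L,V_\lambda)$ are the middle cohomology groups in (U3).

By Lemma 5.4 and (U3), the closure of the Hecke algebra in $\operatorname{End}_\Lambda(L)$ embeds in a product of $p$-adic fields indexed by cuspidal eigensystems. Their Galois representations glue to a continuous determinant over this compact ring [Ch, Example 2.32]. Thus the universal deformation ring $T$ of the residual determinant of $G_{F,S}$ acts on $L$. This ring is Noetherian [Ch, Proposition 3.7]. Theorem 5.5, applied in rank $2n$, gives
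$$\dim L/\mathfrak m_TL\le\tilde\delta:=[F^+:\mathbb Q]\,n(2n-1).$$

Apply Lemma 2.1 with the $t_j$ generating $\mathfrak m_T$. By (3) and (4), every $\widetilde H_i(\partial)_{\widetilde{\mathfrak m}}$ lies in $\mathcal C_{\tilde\delta}$. By (U2), this module has the quotient
$$\Lambda\otimes_{\mathcal O[[H\cap P]]}\big(\widetilde H_i/\mathfrak m\widetilde H_i\big).$$
This quotient is killed by $\widetilde{\mathfrak m}$, hence by $\mathfrak m_T$, so it has dimension at most $\tilde\delta$. Induction preserves $j(\cdot)$ by faithful flatness, so it adds $\dim H-\dim(H\cap P)=d$ to the dimension. Therefore
$$\dim\widetilde H_i/\mathfrak m\widetilde H_i\le\tilde\delta-d=[F:\mathbb Q]\,n(n-1)/2.\qquad∎$$

## 7. Proof of Theorem A

Now let $H$ be a small uniform open subgroup of $\mathrm{GL}_2(\mathbb Q_p)^2$, so that $\Lambda=\mathcal O[[H]]$ has dimension $9$.

The spaces $X_U$ are noncompact $3$-manifolds and $\mathfrak m$ is non-Eisenstein. So the localized completed chain complex has a minimal finite free model in degrees $1$ and $2$. Its homology is $\Lambda$-torsion by Calegari–Emerton [CE1, Theorem 3.4]. The model is therefore a resolution
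$$0\to\Lambda^a\to\Lambda^a\to M\to0,$$
and $M$ is nonzero of dimension $8$.

Since $p$ splits completely in $F$, the main Galois-theoretic result of [CGH] gives representations over the localized derived Hecke algebras at finite level, with no nilpotent ideal. Passing to the limit gives a surjection $R\to\mathbb T$.

### Step 1. Taylor–Wiles levels

We use the standard construction of [ACC, §§6.2 and 6.5]. Enormous image provides an integer $q$ and, for each $N$, a set $Q_N$ of $q$ split Taylor–Wiles places of norm $1$ modulo $p^N$ that kills the dual Selmer group.

Let $R_N$ be the unrestricted deformation ring of $\bar\rho$ for $G_{F,S\cup Q_N}$. Local $H^2$ of $\operatorname{ad}\bar\rho$ vanishes at $S$ and has dimension $2$ at each place of $Q_N$. Poitou–Tate duality gives $h^2\le2q$, and the Euler characteristic formula gives $h^1=5+h^2$. So we can choose surjections
$$R_\infty:=\mathcal O[[y_1,\dots,y_{2q+5}]]\to R_N.$$
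Let $\psi_N:R_\infty\to R$ be their composites with $R_N\to R$.

Let $\Delta_N$ be the maximal $p$-quotient of $\prod_{v\in Q_N}(k_v^\times)^2$. Present $\mathcal O[\Delta_N]$ as a quotient of $S_\infty=\mathcal O[[s_1,\dots,s_{2q}]]$, with augmentation ideal $\mathfrak a=(s_1,\dots,s_{2q})$. Inertia at $Q_N$ makes $R_N$ an $\mathcal O[\Delta_N]$-algebra with $R_N/\mathfrak a=R$. Lift the image of $s_j$ in $R_N$ to $s'_{N,j}\in R_\infty$. Then $\psi_N(s'_{N,j})=0$.

Let $M_N$ be completed $H_1$ at level $U_1(Q_N)$, localized at $\mathfrak m$ and at the chosen eigenvalues at $Q_N$. The corresponding complex is perfect over $\Lambda[\Delta_N]$, and its derived $\Delta_N$-coinvariants recover the original complex [ACC, §6.5]. Thus $M_N$ is the cokernel of an $a\times a$ matrix $d_N$ over $\Lambda[\Delta_N]$, and $M_N/\mathfrak aM_N\cong M$ Hecke-equivariantly.

Let $\mathbb T_N\subset\operatorname{End}_\Lambda(M_N)$ be the closed algebra generated by the diamond operators and the unramified Hecke operators. It surjects onto $\mathbb T$ by Chebotarev's theorem. Local–global compatibility at $Q_N$ [ACC, Theorem 3.1.1, applied as in §6.5] gives $\mathcal O[\Delta_N]$-algebra maps
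$$R_N\to\mathbb T_N/I_N,\qquad I_N^e=0,$$
matching Frobenius traces with Hecke operators, where $e$ is independent of the level. The cited statement is at finite level. It passes to the limit because each finite Hecke quotient admits only finitely many pairs consisting of an ideal and such a map.

The maps from $R_\infty$ to $\mathbb T_N/I_N$ and to $\mathbb T$ agree in $\mathbb T/I_N\mathbb T$, because Frobenius traces topologically generate $R_N$. The map
$$\mathbb T_N\to\mathbb T_N/I_N\times_{\mathbb T/I_N\mathbb T}\mathbb T$$
is surjective, so they have a common lift $R_\infty\to\mathbb T_N$. We obtain an action of $R_\infty$ on $M_N$ that induces $\psi_N$ on $M$. For this action, the $e$-th power of the ideal $(s'_{N,j}-s_j)_j$ kills $M_N$.

### Step 2. Patching

Put $\Lambda_\infty=S_\infty[[H]]$, with maximal ideal $\mathfrak M$, and lift each $d_N$ to $\Lambda_\infty$. By compactness, we may pass to a subsequence along which $d_N$, $\psi_N$ and $s'_{N,j}$ converge, with limits $d_\infty$, $\psi$ and $s'_j$. The map $\psi$ is surjective, as one sees on cotangent spaces.

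Let $M_\infty=\operatorname{coker}d_\infty$. For fixed $r$ and large $N$, we have $M_N/\mathfrak M^r=M_\infty/\mathfrak M^r$. This module is finite. So along a diagonal subsequence, the $R_\infty$-actions and the maps to $M/\mathfrak M^r$ stabilize for every $r$. We obtain a continuous action of $R_\infty$ on $M_\infty$, commuting with $\Lambda_\infty$, such that:

- **(a)** $M_\infty/\mathfrak aM_\infty\cong M$, with $R_\infty$ acting through $\psi$, and $\psi(s'_j)=0$ for all $j$;
- **(b)** the ideal $J=(s'_j-s_j)_j$ acts nilpotently on $M_\infty$.

The square matrix $d_\infty$ has torsion cokernel modulo $\mathfrak a$, so it is injective modulo $\mathfrak a$. It follows that $d_\infty$ is injective and that $s_1,\dots,s_{2q}$ is $M_\infty$-regular. Being torsion of projective dimension one, $M_\infty$ is CM of dimension $2q+8$.

### Step 3. Flatness

By (b), the ideal $\mathfrak a$ is nilpotent on $M_\infty/\mathfrak m_{R_\infty}M_\infty$. By (a), the quotient of this module by $\mathfrak a$ is $M/\mathfrak mM$. So Theorem B gives
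$$\dim M_\infty/\mathfrak m_{R_\infty}M_\infty=\dim M/\mathfrak mM\le2.$$

Apply Lemma 2.2 to the $2q+6$ elements $\varpi,y_1,\dots,y_{2q+5}$. They form an $M_\infty$-regular sequence, and $\dim M/\mathfrak mM=2$. In particular $\operatorname{Tor}_1^{R_\infty}(k,M_\infty)=0$. By the topological Nakayama lemma, $M_\infty$ is a nonzero product of copies of $R_\infty$.

### Step 4. Removing the nilpotent ideal

Let $M'=M_\infty/(s')M_\infty$. By (a) and (b), $\mathfrak a$ is nilpotent on $M'$ and $M'/\mathfrak aM'=M$. Thus $\dim M'=8$. By Lemma 2.2, the sequence $s'$ is $M_\infty$-regular and $M'$ is CM.

Let $L$ be a subquotient of $M_\infty$ for the actions of $\Lambda_\infty$ and $R_\infty$. For either sequence $\sigma=s$ or $\sigma=s'$, put
$$\chi(\sigma,L)=\sum_i(-1)^i\,\ell_8\big(H_i(\sigma;L)\big),$$
where $H_i$ denotes Koszul homology. Each homology module is a subquotient of a finite sum of copies of $M_\infty$ and is killed by a power of $\mathfrak a$. It has dimension at most $8$ by Lemma 2.1. So $\chi(\sigma,-)$ is well defined and additive.

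The filtration of $M_\infty$ by the powers of $J$ is finite, and $s$ and $s'$ act identically on its graded pieces. Since both sequences are regular on $M_\infty$,
$$\ell_8(M')=\chi(s',M_\infty)=\chi(s,M_\infty)=\ell_8(M).$$
The kernel of $M'\to M$ therefore has dimension less than $8$. It is zero because $M'$ is CM.

Consequently $M$ is a nonzero product of copies of $R_\infty/(s')$. This ring acts faithfully on $M$, and it acts through the surjections
$$R_\infty/(s')\to R\to\mathbb T.$$
Both surjections are therefore isomorphisms. The sequence $s'$ is regular on $M_\infty$, hence on $R_\infty$. So $R$ is a complete intersection of dimension $(2q+6)-2q=6$, and $M$ is faithfully flat over it. This proves (1) and (2).

A lift of $\bar\rho$ gives a map $R\to\mathcal O'$ to the integers of a finite extension of $E$. The module $M\otimes_R\mathcal O'$ is a nonzero product of copies of $\mathcal O'$. Its continuous dual is the corresponding eigenspace in completed $H^1$, which proves (3). ∎
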